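\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\HH}{\mathsf{HH}}
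\newcommand{\HC}{\mathsf{HC}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\lm}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
\newcommand{\p}{\partial}

\begin{document}
\title[Frobenius manifold of a Landau--Ginzburg orbifold]{Holomorphic Frobenius manifold of an arbitrary Landau--Ginzburg orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any isolated hypersurface singularity $f$ and any finite group $G\subset\SL_N(\CC)$ of its symmetries, we prove that the pair $(f,G)$ has a primitive form, and that every primitive form defines a holomorphic Frobenius manifold. Its coordinates include all even twisted sectors. This extends the theory of K.~Saito and M.~Saito to Landau--Ginzburg orbifolds, with no homogeneity assumption on $f$ and no commutativity assumption on $G$.

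The main point is convergence, which we prove for all smooth and proper $\ZZ/2$--graded Calabi--Yau categories with Hodge--to--de Rham degeneration. We show that the Getzler connection of a versal deformation has a basis in which its matrices are holomorphic in the parameters and of Gevrey class in the cyclic variable. Convergence of the Frobenius structure then follows from the Cauchy--Kovalevskaya theorem.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In genus zero, mirror symmetry compares two Frobenius manifolds. The first is built from enumerative invariants. For a Landau--Ginzburg model, the second is built from a function $f$ with an isolated critical point. It lives on the base of the universal unfolding of $f$ and depends on a primitive form $\zeta$. Primitive forms were introduced by K.~Saito \cite{SaK}, and M.~Saito \cite{SaM1} proved that they exist for every $f$.

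The resulting Frobenius manifold $M_f^\zeta$ is a germ of a complex manifold. It therefore has points other than the origin, and one can speak of its semisimple locus, its Stokes data and its analytic continuation (cf. \cite{He}).

\subsection*{Symmetry groups}
Mirror symmetry also requires the pairs $(f,G)$, where $G\subset\SL_N(\CC)$ is a finite group preserving $f$. The state space of such a \emph{Landau--Ginzburg orbifold} has one sector for each conjugacy class of $G$. The twisted sectors do not correspond to deformations of the function $f$, so the classical construction does not reach them.

Basalaev and Takahashi \cite{BT} pointed to the lack of an equivariant theory of primitive forms. For cusp polynomials with diagonal symmetry they replaced it by a list of axioms, and identified a Frobenius manifold obeying these axioms with the quantum cohomology of an orbifold projective line. Certain orbifolds in two variables were studied in \cite{HLL}, and those of types $A$ and $D$ in \cite{BR}.

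The closest earlier work is that of Tu \cite{Tu1,Tu2}. He defined primitive forms of $(f,G)$ through the formal deformation theory of the category $\MF_G(f)$ of equivariant matrix factorizations, and showed that this recovers K.~Saito's notion when $G=\{\id\}$. He proved that a primitive form exists when $f$ is an invertible polynomial and $G$ is diagonal. The Frobenius manifolds obtained in this way are formal: their potentials are power series with no bound on the coefficients.

\subsection*{In this paper}
We prove existence and convergence for all pairs $(f,G)$.

\begin{theorem*}[Theorem~\ref{theorem: main} in the text]
Let $f$ have an isolated critical point at $0\in\CC^N$ and let $G\subset\SL_N(\CC)$ be a finite group preserving $f$. Then $(f,G)$ has a primitive form. Every primitive form $\zeta$ defines a germ of a holomorphic Frobenius manifold $M^\zeta_{(f,G)}$, whose tangent algebra at the origin is $\HH^{\mathrm{even}}(\MF_G(f))$.

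For every $G$--invariant primitive form $\zeta_f$ of $f$, one can choose $\zeta$ so that the untwisted sector of $M^\zeta_{(f,G)}$ is the Frobenius manifold $(M_f^{\zeta_f})^G$, with the metric rescaled by a constant.
\end{theorem*}

We also compute the conformal dimension and the degrees of the flat coordinates, and we show that the character group of $G$ acts on the manifold. The corresponding properties are among the axioms of \cite{BT}.

\subsection*{Calabi--Yau categories and convergence}
The construction of Frobenius manifolds from Calabi--Yau categories is a general problem of mirror symmetry (cf. \cite{Ta}). Its formal part is developed in \cite{CLT,AT,Tu2}, following Barannikov \cite{Bar}. Our convergence proof works in this generality.

\begin{corollary*}[Corollary~\ref{corollary: categories} in the text]
Let $\mathcal C$ be a smooth and proper $\ZZ/2$--graded Calabi--Yau category over $\CC$ whose Hodge--to--de Rham spectral sequence degenerates. Then the formal Frobenius manifold of every primitive form of $\mathcal C$ converges.
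\end{corollary*}

This corollary uses the regularity theorem in the recent preprint \cite{Ch}. The theorem on Landau--Ginzburg orbifolds does not. Formal Frobenius manifolds that are semisimple at the origin always converge \cite{Co}, but our tangent algebras are usually far from semisimple.

There are two difficulties. First, the Gerstenhaber bracket loses a derivative, so the usual majorant for the Kuranishi series does not apply. We use smoothness to find a homotopy on the Hochschild complex whose commutators with derivations are bounded. Newton's method then gives a convergent versal deformation. Second, without a $\ZZ$--grading the Getzler connection is an infinite series in the cyclic variable $u$. We bound its $k$--th coefficient by $c^{k+1}k!$ and show that this bound survives the passage to flat coordinates.

Several tools come from elsewhere. The existence of primitive forms rests on the Hodge--theoretic method of \cite{SaM1}. Factorial bounds in $u$ occur there as microdifferential operators, and they are combined with Birkhoff factorization in the convergence results for quantum cohomology of \cite{Ir,CCIT}. For $A_\infty$--algebras with exponential bounds see \cite{vG} and the references there. Newton iteration on shrinking domains is classical.

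\subsection*{Organization of the paper}
Section~\ref{section: objects} sets up the sectors and the linear algebra of Brieskorn lattices. Section~\ref{section: formal} recalls the formal Frobenius manifold of a Calabi--Yau algebra, and Section~\ref{section: trivial} the case $G=\{\id\}$. The cyclic homology of $\MF_G(f)$ is described in Section~\ref{section: cyclic}. The main theorem is stated in Section~\ref{section: main} and proved in Section~\ref{section: proof}. Section~\ref{section: examples} contains examples.

\section{Landau--Ginzburg orbifold and Brieskorn lattices}\label{section: objects}

\subsection{Sectors}
Let $f\in\CC[x_1,\dots,x_N]$ have an isolated critical point at the origin, with $f(0)=0$. Only the germ at the origin matters. Let $G\subset\SL_N(\CC)$ be a finite group preserving $f$.

For $g\in G$ put $N_g:=\dim\Fix(g)$ and $f^g:=f|_{\Fix(g)}$. A critical point of $f^g$ is a critical point of $f$, so the origin is an isolated critical point of $f^g$. Set
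\[
\Omega_{f^g}:=\Omega^{N_g}_{\Fix(g),0}\big/df^g\wedge\Omega^{N_g-1}_{\Fix(g),0},
\qquad
\mu_{f,G}:=\dim\Big(\bigoplus_{N_g\equiv N\ (2)}\Omega_{f^g}\Big)^G.
\]
Here $\Omega_{f^g}=\CC$ if $N_g=0$, and $G$ permutes the summands by conjugation.

\subsection{Lattices and opposite subspaces}
A \emph{lattice} is a free $\CC[[u]]$--module $\cH$ of finite rank with a connection $\nabla_u:\cH\to u^{-2}\cH$. We write
\[
\cK:=\cH[u^{-1}],\qquad \theta:=u\nabla_u.
\]
A \emph{pairing} on $\cH$ is a map $K:\cH\times\cH\to\CC[[u]]$ that is $\CC[[u]]$--linear in the first argument, is non-degenerate modulo $u$, and satisfies
\[
K(a,b)(u)=K(b,a)(-u),\qquad u\p_uK(a,b)=K(\theta a,b)+K(a,\theta b).
\]
The basic example is the Brieskorn lattice with its higher residue pairing,
\[
\cH_f:=\Omega^N_{\CC^N,0}[[u]]\big/(u\,d-df\wedge)\,\Omega^{N-1}_{\CC^N,0}[[u]],
\qquad \nabla_u=\p_u+\frac{f}{u^2}-\frac{N}{2u}.
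\]

\begin{definition}
A subspace $\cL\subset\cK$ is called \emph{opposite} if
\[
\cK=\cH\oplus\cL,\quad u^{-1}\cL\subset\cL,\quad \theta\cL\subset\cL,\quad K(\cL,\cL)\subset u^{-2}\CC[u^{-1}].
\]
\end{definition}

The space $\cB:=\cH\cap u\cL$ then maps isomorphically onto both $\cH/u\cH$ and $u\cL/\cL$. We call $b\in\cB$ \emph{homogeneous of weight} $\beta$ if $\theta b-\beta b\in\cL$. Opposite subspaces are equivalent to the good splittings of \cite{AT,Tu2}, the image of the splitting being $\cB$.

\subsection{Hodge splittings}
Assume that $\cK$ is regular singular and that the eigenvalues of $\theta$ are real. Let $\cK^\beta$ be the generalized eigenspace with eigenvalue $\beta$, so that $u\cK^\beta=\cK^{\beta+1}$. Every element of $\cK$ is a series $\sum_\beta a_\beta$ with $a_\beta\in\cK^\beta$ and $\beta$ bounded below. Its first non-zero term is its \emph{leading term}.

The leading terms of the elements of $\cH$ span a graded free $\CC[u]$--module $\gr\cH$, with $\gr\cH[u^{-1}]=\bigoplus_\beta\cK^\beta$. Any lift of a homogeneous basis of $\gr\cH$ is a basis of $\cH$. Let $\sn$ be the operator equal to $u(\theta-\beta)$ on $\cK^\beta$. It is $\CC[u]$--linear, and it preserves $\gr\cH$ because $u\theta$ preserves $\cH$.

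\begin{definition}
A \emph{Hodge splitting} of $\cH$ is a graded section of the projection $\gr\cH\to\gr\cH/u\gr\cH$ that commutes with $\sn$.
\end{definition}

This notion does not involve a pairing. The existence of a Hodge splitting passes to direct sums and to direct summands of lattices.

\begin{lemma}\label{lemma: opposite}
Let $\cH$ admit a Hodge splitting. Let $K$ be any pairing on $\cH$, and let $\Sigma$ be a finite group of automorphisms of $(\cH,\nabla_u,K)$. Then there is a $\Sigma$--stable opposite subspace for which $\cB$ is spanned by homogeneous elements. Taking leading terms identifies the elements of weight $\beta$ with the degree $\beta$ part of $\gr\cH/u\gr\cH$.
\end{lemma}
\begin{proof}
Flatness of $K$ gives $K(\cK^\beta,\cK^{\beta'})\subset\CC u^{\beta+\beta'}$, read as zero if $\beta+\beta'\notin\ZZ$. It then gives $K(\sn a,b)=K(a,\sn b)$. Comparing leading terms, we see that $K$ takes values in $\CC[u]$ on $\gr\cH$. The Gram determinant of a homogeneous basis of $\gr\cH$ is a non-zero monomial. It is the leading term of the Gram determinant of a basis of $\cH$, so it is a constant.

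Average a Hodge splitting over $\Sigma$ and let $P$ be its image. Then $\gr\cH=P[u]$ and $\sn P\subset P$. Let $K_0$ be the sesquilinear extension to $P[u]$ of the form $K|_{P\times P}\bmod u$. It is non-degenerate by the previous paragraph. Define a $\CC[u]$--linear operator $S$ by $K(a,b)=K_0(Sa,b)$.

The operator $S$ has degree zero and $S\equiv1\bmod u$, so it is unipotent. It is self-adjoint for $K_0$ because both forms are symmetric. It commutes with $\Sigma$, and it commutes with $\sn$ because $\sn$ is self-adjoint for both forms. The polynomial $S^{-1/2}$ in $S$ has the same properties. After replacing $P$ by $S^{-1/2}P$ we have $K(P,P)\subset\CC$.

Put $\cL:=u^{-1}P[u^{-1}]$. It is stable under $\theta$, which acts on $\cK^\beta$ as $\beta+u^{-1}\sn$. It is a graded complement of $\gr\cH$ in $\bigoplus\cK^\beta$. Removing leading terms one at a time gives $\cK=\cH\oplus\cL$. So $\cL$ is opposite, and $\theta$ acts on $u\cL/\cL\cong P$ by the grading.

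Finally, let $b=b_0+l\in\cB$, with $b_0\in P$ non-zero and homogeneous and $l\in\cL$. The leading term of $b$ lies in $\gr\cH$, and $\cL\cap\gr\cH=0$. So the leading term is $b_0$.
\end{proof}

\section{Formal Frobenius manifold of a Calabi--Yau algebra}\label{section: formal}

All spaces are $\ZZ/2$--graded, all commutators are graded, and Hochschild complexes are reduced.

\begin{definition}
By a \emph{Calabi--Yau algebra} of parity $N$ we mean a finite-dimensional, strictly unital, minimal $A_\infty$--algebra $(A,m)$ over $\CC$ that is homologically smooth and has a non-degenerate cyclic pairing of parity $N$. We say that it has the \emph{degeneration property} if $\HC^-_*(A)$ is free over $\CC[[u]]$.
\end{definition}

A smooth and proper Calabi--Yau category is Morita equivalent to such an algebra \cite{KS,AT}. In this section $A$ is a Calabi--Yau algebra with the degeneration property.

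\subsection{Versal family}
Let $\fg:=C^*(A)[1]$ be the Hochschild cochain complex with the Gerstenhaber bracket. Put $\mu:=\dim\HH^{\mathrm{even}}(A)$, $R:=\CC[[t_1,\dots,t_\mu]]$ and $\p_a:=\p/\p t_a$. A deformation $\cA$ of $A$ over $R$ is given by $\nu=m+\gamma$, where $\gamma\in\fg[[t]]$ is odd, vanishes at $t=0$, and $[\nu,\nu]=0$. It may be curved. Its complexes are completed $t$--adically.

On the negative cyclic complex $(C_*(A)[[t,u]],b+uB)$ of $\cA$ one has Getzler's operators \cite{Ge} and their analogue in the $u$--direction \cite{CLT}:
\begin{equation}\label{eq: Getzler}
\nabla_a=\p_a-\frac{\iota\{\p_a\nu\}}{u},\qquad
\nabla_u=\p_u+\frac{\Gamma}{2u}+\frac{\iota\{\sum_k(2-k)\nu^{(k)}\}}{2u^2}.
\end{equation}
Here $\nu^{(k)}$ is the $k$--ary part of $\nu$, the operator $\Gamma$ is minus the length of a chain, and $\iota\{\varphi\}=b\{\varphi\}+uB\{\varphi\}$, where
\begin{align*}
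b\{\varphi\}(a_0|\dots|a_n)&=\sum\pm\,\nu(a_{j+1},\dots,\varphi(\dots),\dots,a_0,\dots,a_i)\,|\,a_{i+1}|\dots|a_j,\\
B\{\varphi\}(a_0|\dots|a_n)&=\sum\pm\,1\,|\,a_{j+1}|\dots|\varphi(\dots)|\dots|a_0|\dots|a_j.
\end{align*}
The signs, given in \cite[Section~2]{AT}, play no role in our estimates.

\begin{theorem}[{\cite[Section~2]{Tu2}, \cite{Tu3}}]\label{theorem: formal family}
There is a deformation $\cA=(A,\nu)$ over $R$, from which every formal deformation of $A$ is obtained by pull-back, with the following properties.
\begin{enumerate}
\item[(i)] $\HH^*(\cA)$ and $\HH_*(\cA)$ are free over $R$, and $\HC^-_*(\cA)$ is free over $R[[u]]$. All three have rank $\dim\HH^*(A)=\dim\HH_*(A)$.
\item[(ii)] The classes of the cocycles $\p_a\nu$ form an $R$--basis of $\HH^{\mathrm{even}}(\cA)$.
\item[(iii)] The operators \eqref{eq: Getzler} induce a flat connection on the parity $N$ part $\cH_R$ of $\HC^-_*(\cA)$. The categorical higher residue pairing $K$ is flat and non-degenerate on $\cH_R$.
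\end{enumerate}
\end{theorem}

These structures are natural with respect to $A_\infty$--morphisms and Morita equivalences, the pairing being preserved by equivalences (cf. \cite{She,CLT,OS}). By a \emph{versal family} we mean any $\nu$ obtained from the one in the theorem by a formal change of the coordinates $t$ and a strictly unital $R$--linear $A_\infty$--isomorphism. We do not require it to be cyclic. The fibre of $\cH_R$ at $t=0$ is a lattice $\cH$ with a pairing.

\subsection{Primitive forms}
A \emph{primitive datum} is a pair $(\cL,\zeta_0)$, where $\cL\subset\cK$ is an opposite subspace and $\zeta_0\in\cB$ is a homogeneous element whose class generates $\HH_*(A)$ over $\HH^*(A)$. Let $\beta_0$ be the weight of $\zeta_0$.

Parallel transport embeds $\cH_R$ in $\cK[[t]]$ so that $\nabla_a$ becomes $\p_a$. One has $\cK[[t]]=\cH_R\oplus\cL[[t]]$. Define $\zeta$ and $\tau$ by
\begin{equation}\label{eq: zeta}
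\{\zeta\}=\cH_R\cap\big(\zeta_0+\cL[[t]]\big),\qquad \tau:=[u(\zeta-\zeta_0)]\in(u\cL/\cL)[[t]].
\end{equation}

\begin{theorem}[{\cite{Bar,LLS}, \cite[Section~4]{AT}}]\label{theorem: formal Frobenius}
The elements $\zeta$ obtained in this way are exactly the primitive forms of $A$. The components $\tau_1,\dots,\tau_\mu$ of $\tau$ are formal coordinates, and the elements $s_a:=u\,\p\zeta/\p\tau_a$ form a basis of $\cH_R$ that restricts to a basis of $\cB$. For vector fields $X,Y$ that are constant in the coordinates $\tau$, the formulae
\begin{equation}\label{eq: Frobenius}
\begin{aligned}
u\,XY\zeta&=(X\circ Y)\zeta, &\qquad \eta(X,Y)&=K(uX\zeta,uY\zeta),\\
u\,e\zeta&=\zeta, & (\theta+E)\zeta&=\beta_0\zeta
\end{aligned}
\end{equation}
define a formal Frobenius structure $(\eta,\circ,e,E)$ with flat coordinates $\tau$. Its conformal dimension is $-2\beta_0$, and its algebra at the origin is $\HH^{\mathrm{even}}(A)$. For a homogeneous basis of $\cB$, the coordinate dual to an element of weight $\beta$ has degree $1+\beta_0-\beta$.
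\end{theorem}

We refer to \cite{Du,He} for the axioms of a Frobenius manifold. In flat coordinates $\eta$ and $e$ are constant and $E$ is affine. So the structure is holomorphic near the origin if and only if the structure constants of $\circ$ are convergent series in $\tau$. In this case we say that it \emph{converges}.

\section{Primitive forms with a trivial symmetry group}\label{section: trivial}

The category $\MF(f)$ is generated by the stabilization $\CC^{\mathrm{st}}$ of the residue field \cite{Dy}.

\begin{theorem}[\cite{Tu1}]\label{theorem: comparison}
The algebra $\End(\CC^{\mathrm{st}})$ has a minimal model $A_f$ that is a Calabi--Yau algebra of parity $N$. Every formal unfolding $F$ of $f$ defines a deformation $A_F$ of $A_f$. For the universal unfolding this deformation is versal, and $\HC^-_*(A_F)$ is isomorphic to the formal Brieskorn lattice of $F$. The isomorphism respects the connections, and it respects the pairings up to a non-zero constant.
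\end{theorem}

In particular $\HC^-_*(A_f)\cong\cH_f$, and Theorem~\ref{theorem: formal Frobenius} gives back the manifolds $M_f^\zeta$. The model and the isomorphism are given by the formality maps of Kontsevich and Shoikhet, so they commute with linear changes of the variables.

\begin{theorem}[{\cite{Va,SS,SaM1}, \cite[Remark~3.11]{SaM2}}]\label{theorem: Hodge}
The lattice $\cH_f$ is regular singular and admits a Hodge splitting. The degrees occurring in $\gr\cH_f/u\gr\cH_f$ are the numbers $\alpha-N/2$, where $\alpha$ runs over the exponents of $f$, which are rational numbers in $(0,N)$. The smallest exponent $\alpha_f$ has multiplicity one. An element of $\cH_f$ has a leading term of degree $\alpha_f-N/2$ if and only if its class in $\Omega_f$ is the class of a volume form.
\end{theorem}

We recall where the splitting comes from (see also \cite[Chapters~7 and~10]{He}). Each $\cK^\beta$ is a generalized eigenspace of the monodromy on vanishing cohomology. Its subspaces $\cK^\beta\cap u^k\gr\cH_f$ form the Hodge filtration of Steenbrink's mixed Hodge structure, and $\theta-\beta$ is a multiple of a morphism of type $(-1,-1)$. Deligne's bigrading $I^{p,q}$ is functorial. So the subspaces $\bigoplus_qI^{p,q}$ split the Hodge filtration, and $\theta-\beta$ lowers $p$ by exactly one. This is a Hodge splitting. For $N=0$ the lattice is trivial, and we assign to it the exponent $0$.

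\begin{corollary}\label{corollary: invariant form}
The algebra $A_f$ has a $G$--invariant primitive datum $(\cL_f,\zeta_{f,0})$ in which $\zeta_{f,0}$ has weight $\alpha_f-N/2$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lemma: opposite} with $\Sigma=G$. The elements of $\cB$ of weight $\alpha_f-N/2$ form a $G$--stable line. It maps isomorphically onto $\Omega_f/(x_1,\dots,x_N)\Omega_f$, on which $G\subset\SL_N(\CC)$ acts trivially. A non-zero element of this line generates $\HH_*(A_f)=\Omega_f$ over the Jacobian algebra $\HH^*(A_f)$.
\end{proof}

\section{Cyclic homology of a Landau--Ginzburg orbifold}\label{section: cyclic}

The category $\MF_G(f)$ is smooth and proper, and it is generated by the object induced from $\CC^{\mathrm{st}}$ \cite[Section~2.5]{PV}. The smash product $A_{f,G}:=A_f\rtimes G$ is a minimal model for the endomorphisms of this generator. It is cyclic of parity $N$ because $G\subset\SL_N(\CC)$ \cite[Section~3]{Tu1}.

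\subsection{Decomposition into sectors}
Let $g\in G$ and let $\lambda$ be a root of unity. Restricting a factorization to $\Fix(g)$ and taking the $\lambda$--eigenspace of $g$ defines a dg functor $\mathrm{Res}_{g,\lambda}:\MF_G(f)\to\MF(f^g)$. On Hochschild and cyclic complexes put
\[
\rho_g:=\sum_\lambda\lambda\cdot(\mathrm{Res}_{g,\lambda})_*.
\]
The equivariant Hochschild--Kostant--Rosenberg theorem states that these maps give an isomorphism
\begin{equation}\label{eq: HKR}
(\rho_g)_{g\in G}:\ \HH_*(\MF_G(f))\longrightarrow\Big(\bigoplus_{g\in G}\HH_*(\MF(f^g))\Big)^G.
\end{equation}
See \cite[Section~2.5]{PV}, and \cite[Theorem~1.1 and Section~4]{CKS} for this description of the map. The latter is applied to an invariant affine neighbourhood of $0$ that contains no other critical point.

\begin{proposition}\label{prop: sectors}
The algebra $A_{f,G}$ has the degeneration property, and the maps $\rho_g$ identify its lattice with
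\[
\cH_{f,G}=\Big(\bigoplus_{N_g\equiv N\ (2)}\cH_{f^g}\Big)^G=\cH_\id\oplus\cH_\tw,
\]
where $\cH_\id$ is the summand with $g=\id$ and $\cH_\tw$ collects the others. Both summands are regular singular and admit Hodge splittings.
\end{proposition}
\begin{proof}
The map $(\rho_g)$, followed by averaging over $G$, is a morphism of mixed complexes. It is a quasi-isomorphism by \eqref{eq: HKR}, so it is an isomorphism on $\HC^-_*$. By Theorem~\ref{theorem: comparison} the module $\HC^-_*(\MF(f^g))=\cH_{f^g}$ is free and has parity $N_g$. This gives the degeneration property, which is also proved in \cite{HLP}.

Each $\rho_g$ is a linear combination of maps induced by dg functors, so it commutes with $\nabla_u$. Thus $\cH_\id$ and $\cH_\tw$ are direct summands of a sum of Brieskorn lattices, and Theorem~\ref{theorem: Hodge} applies.
\end{proof}

\subsection{Untwisted sector}
Let $\ind:\cH_f\to\cH_{f,G}$ be the map given by the induction functor, that is, by the inclusion $A_f\subset A_f\rtimes G$.

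\begin{proposition}\label{prop: induction}
\begin{enumerate}
\item[(a)] The map $\ind$ factors through averaging over $G$ and gives an isomorphism of lattices $\cH_f^G\to\cH_\id$. This isomorphism multiplies the pairing by $|G|$. The summands $\cH_\id$ and $\cH_\tw$ are orthogonal.
\item[(b)] If $\omega\in\Omega_f^G$ is the class of a volume form, then $\ind\omega$ generates $\HH_*(A_{f,G})$ over $\HH^*(A_{f,G})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) An induced factorization is a sum indexed by $G$, and $g$ permutes the summands freely. So the composite of induction with $\mathrm{Res}_{g,\lambda}$ is the same functor, up to isomorphism, for all $\lambda$ whose order divides that of $g$. Therefore $\rho_g\ind=0$ for $g\ne\id$, while $\rho_\id\ind=\sum_{g\in G}g_*$. This proves the first assertion.

The categorical pairing is the map on cyclic homology induced by the bimodule $\Hom(-,-)$ \cite{Shk}. Induction is adjoint to the forgetful functor, so
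\begin{equation}\label{eq: adjunction}
K(\ind a,b)=K(a,\rho_\id\, b).
\end{equation}
The rest of (a) follows.

(b) For a Calabi--Yau algebra $A$, the Mukai pairing $\langle\,,\rangle=K|_{u=0}$ identifies the $\HH^*(A)$--module $\HH_*(A)$ with $\HH_*(A)^*=\HH^*(A,A^*)$ \cite[Section~2.3]{AT}. The generators of the last module are the quasi-isomorphisms of bimodules. Hence a class $\omega'$ is a generator if and only if the form $(a,b)\mapsto\langle\omega',[ab]\rangle$ on $A$ is non-degenerate.

Let $Z$ be the generator of $\MF_G(f)$. As an object of $\MF(f)$ it is a sum of copies of $\CC^{\mathrm{st}}$. So $\omega$ defines a non-degenerate $G$--invariant form on $H^*\End_{\MF(f)}(Z)$. By \eqref{eq: adjunction}, the form defined by $\ind\omega$ is its restriction to the subspace $A_{f,G}$ of invariants. This restriction is non-degenerate.
\end{proof}

\section{Frobenius manifold of a Landau--Ginzburg orbifold}\label{section: main}

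\begin{definition}[\cite{Tu2}]
A \emph{primitive form of the pair $(f,G)$} is a primitive form $\zeta$ of the algebra $A_{f,G}$. Its formal Frobenius manifold is denoted by $M^\zeta_{(f,G)}$.
\end{definition}

\begin{theorem}\label{theorem: main}
Let $f$ have an isolated critical point at $0\in\CC^N$ and let $G\subset\SL_N(\CC)$ be a finite group preserving $f$.
\begin{enumerate}
\item[(a)] For every primitive form $\zeta$ of $(f,G)$, the structure $M^\zeta_{(f,G)}$ converges. It is a germ of a holomorphic Frobenius manifold of rank $\mu_{f,G}$, with tangent algebra $\HH^{\mathrm{even}}(\MF_G(f))$ at the origin.
\item[(b)] The function $f$ has a $G$--invariant primitive form. For every such form $\zeta_f$ there is a primitive form $\zeta$ of $(f,G)$ with the following two properties.
\begin{description}
\item[(invariant sector)] The vanishing of the twisted flat coordinates defines a Frobenius submanifold. It is isomorphic to $(M_f^{\zeta_f})^G$, with the metric multiplied by a non-zero constant.
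\item[($G$--grading)] Every character $\chi$ of $G$ acts on $M^\zeta_{(f,G)}$ by an automorphism. It multiplies the flat coordinates of the sector of $g$ by $\chi(g)$.
\end{description}
\item[(c)] In {\rm (b)} one can choose $\zeta_f$ and $\zeta$ so that the conformal dimension is $N-2\alpha_f$, and the flat coordinate attached to an invariant class of exponent $\alpha$ in $\Omega_{f^g}$ has degree
\[
1+\alpha_f-\alpha-\frac{N-N_g}{2}.
\]
\end{enumerate}
\end{theorem}

Part (a) is a special case of the next theorem.

\begin{theorem}\label{theorem: convergence}
Let $A$ be a Calabi--Yau algebra with the degeneration property, and assume that $\nabla_u$ is regular singular on $\cK$. Then the formal Frobenius manifold of every primitive form of $A$ converges.
\end{theorem}

By \cite[Theorem~1.2]{Ch}, the connection $\nabla_u$ on the periodic cyclic homology of every smooth and proper $\ZZ/2$--graded dg category over $\CC$ is regular singular. This removes the last hypothesis.

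\begin{corollary}\label{corollary: categories}
Let $\mathcal C$ be a smooth and proper $\ZZ/2$--graded Calabi--Yau category over $\CC$ with the degeneration property. Then the formal Frobenius manifold of every primitive form of $\mathcal C$ converges.
\end{corollary}

\begin{remark}
As in \cite{Tu2}, only the even Hochschild classes serve as coordinates. For a general category we prove convergence, but we do not claim that a primitive form exists.
\end{remark}

\section{Proof of the main theorem}\label{section: proof}

Sections~\ref{section: words}--\ref{section: flat coordinates} prove Theorem~\ref{theorem: convergence}. Section~\ref{section: end} deduces Theorem~\ref{theorem: main}. The letter $c$ denotes positive constants that may change from line to line.

\subsection{Hochschild complexes as spaces of words}\label{section: words}
Fix a homogeneous basis of $A$ that contains the unit, and let $\bar A$ be spanned by the other basis vectors. Let $y_1,y_2,\dots$ be the dual coordinates on $\bar A[1]$, and let $T:=\CC\langle\!\langle y_1,y_2,\dots\rangle\!\rangle$ be the dual of the tensor coalgebra of $\bar A[1]$. We treat two complexes at the same time:
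\[
\fg=A[1]\otimes T,\qquad D:=C_*(A)^*=A^*\otimes T.
\]
Write $C=W\otimes T$ for either of them. A \emph{monomial} is the tensor product of a basis vector of $W$ and a word, and its \emph{length} is that of the word. Let $F^k\subset C$ consist of the series in monomials of length at least $k$. Let $\|\cdot\|_1$ be the $\ell^1$--norm in the monomial basis, and also the associated operator norm.

For a cochain $\gamma$, let $d_\gamma$ be the operator $[\gamma,-]$ on $\fg$, or the transpose of the Lie derivative along $\gamma$ on $D$. The differential of $C$ is $d_m$. If $\gamma\in\fg$ is a monomial of length $k$, then $d_\gamma$ changes length by $k-1$ and
\begin{equation}\label{eq: d gamma}
d_\gamma=\p_\gamma+J_\gamma,\qquad \|J_\gamma\|_1\le k.
\end{equation}
Here $\p_\gamma$ is a derivation of $T$. It sends at most one letter to the word of $\gamma$, up to sign, and the other letters to zero. The operator $J_\gamma$ collects the terms in which one of the $k$ inputs of $\gamma$ is used by the cochain, or by the entry $a_0$ of the chain.

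The structure $m$ itself is not a reduced cochain. We write $m=m^e+\bar m$, where $m^e$ consists of the products with the unit and $\bar m\in\fg$. The operator $d_{m^e}$ is bounded and raises length by one.

For a word $v$ define operators on $T$ by
\[
\lm_v(w):=vw,\qquad \rt_v(w):=(-1)^{|v||w|}wv,\qquad \sigma_v(vw):=w,
\]
where $|\cdot|$ is the parity and $\sigma_v$ kills the words that do not begin with $v$. A \emph{Toeplitz operator} on $C$ is an element of the algebra generated by $\End(W)$ and these operators; only finite sums are allowed. Such an operator is bounded and changes length by a bounded amount. The operator $1-\sum_i\lm_{y_i}\sigma_{y_i}$ is the projector onto the empty word. So every operator with finitely many non-zero matrix entries is a Toeplitz operator.

The derivation $\p_\gamma$ is in general unbounded, but its commutators with Toeplitz operators are bounded.

\begin{lemma}\label{lemma: commutator}
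For every Toeplitz operator $h$ there is a constant $c$ such that $\|[d_\gamma,h]\|_1\le c(1+k)$ for all $k$ and all monomials $\gamma\in\fg$ of length $k$.
\end{lemma}
\begin{proof}
By \eqref{eq: d gamma} and the Leibniz rule, it is enough to bound the commutators of $\p=\p_\gamma$ with the generators. It commutes with $\End(W)$, and
\[
[\p,\lm_{y_i}]=\lm_{\p y_i},\qquad [\p,\rt_{y_i}]=\rt_{\p y_i},\qquad
[\sigma_{y_i},\p]=\sum_j\sigma_{y_i}\lm_{\p y_j}\sigma_{y_j}.
\]
The last identity is checked on a word $y_jw$, where the two terms containing $\p w$ cancel. Each right hand side has norm at most $1$.
\end{proof}

\subsection{A homotopy of Toeplitz type}
The next proposition is where we use smoothness of $A$ directly.

\begin{proposition}\label{prop: homotopy}
There are an odd Toeplitz operator $h$ and an even projector $\pi_0$ on $C$ with the following properties. The projector preserves length, kills all sufficiently long monomials, and has rank $\dim H(C,d_m)$. The operator $[d_m,h]-(1-\pi_0)$ maps $F^k$ to $F^{k+1}$ for every $k$.
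\end{proposition}
\begin{proof}
Write $d=d_m$. It preserves each $F^k$.

{\bf Step 1: a null-homotopy of bimodules.}
We use the Koszul dual description of bimodules (cf. \cite{LH}, \cite[Section~7]{Po}). Let $w_m\in T$ be the component of $\bar m$ along the unit, with the sign chosen so that $\p_{\bar m}^2=[w_m,-]$. A strictly unital $A_\infty$--bimodule structure on a finite-dimensional space $W$ is an odd operator on the complete free $T$--bimodule
\[
\cE=T\,\widehat\otimes\,W\,\widehat\otimes\,T
\]
that satisfies the Leibniz rule with respect to $\p_{\bar m}$ and has square $[w_m,-]$. Morphisms and homotopies are maps of $T$--bimodules. The linear part of a morphism is its reduction modulo the letters. Homotopy classes of morphisms are the morphisms of the derived category of $A$--bimodules.

The Hochschild cochain complex with coefficients in $W$ is the completed quotient $\cE/[T,\cE]=W\otimes T$. For $W=A[1]$ and for $W=A^*$ it is our complex $(C,d)$.

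Let $T_k$ be the span of the words of length $k$, and let $T_{\ge k}$ be the ideal they generate. The sub-bimodule $\cE_k:=T\,\widehat\otimes\,W\,\widehat\otimes\,T_{\ge k}$ is stable under the differential and is free on $W\otimes T_k$. So it is again a finite-dimensional $A_\infty$--bimodule. The inclusion $\cE_{k+1}\to\cE_k$ sends each generator to a generator multiplied by a letter. Its linear part is therefore zero, and it induces zero on the cohomology of the $A_\infty$--bimodules.

Let $\Lambda$ be the enveloping algebra of a dg model of $A$. It is smooth. So for some $L$ its diagonal bimodule is a summand of an iterated extension of $L$ free bimodules. Tensoring shows that every $\Lambda$--module is a summand of an iterated extension of $L$ free modules. A morphism that is zero on cohomology kills all morphisms from free modules. By induction, a composite of $L$ such morphisms is zero; this is the ghost lemma \cite[Lemma~4.11]{Ro}. Hence the inclusion $\cE_L\to\cE$ is null-homotopic.

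{\bf Step 2: passage to $C$.}
Take the quotients by commutators with $T$. The inclusion $\cE_L\to\cE$ becomes the inclusion $F^L\to C$. The homotopy is a map of bimodules, so it becomes an operator
\begin{equation}\label{eq: H}
H=\sum_{v,a,b}H_{v,a,b}\otimes\lm_a\rt_b\,\sigma_v,\qquad H_{v,a,b}\in\End(W).
\end{equation}
Here $v$ runs over the words of length $L$, and $a,b$ run over all words. This formula defines $H$ on the whole of $C$. The chain map $\kappa:=1-[d,H]$ vanishes on $F^L$. In particular, every cocycle in $F^L$ is a coboundary.

{\bf Step 3: correction on short words.}
Let $Z\subset C$ be the space of cocycles. Give $Z$, $Z/(Z\cap F^L)$ and $H(C,d)$ the induced filtrations. Choose a filtered retraction $C/F^L\to Z/(Z\cap F^L)$ and a filtered section $H(C,d)\to Z$, both even. The composite
\[
\pi:\ C\to C/F^L\to Z/(Z\cap F^L)\to H(C,d)\to Z\subset C
\]
is a filtered projector of rank $\dim H(C,d)$. It is a chain map inducing the identity on cohomology. So $1-\pi=[d,h_0]$ for some odd linear map $h_0$. Put
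\[
\tilde h:=h_0\kappa+(1-\pi)H=H+(h_0\kappa-\pi H).
\]
Then $[d,\tilde h]=(1-\pi)\kappa+(1-\pi)(1-\kappa)=1-\pi$.

Only finitely many terms of \eqref{eq: H} fail to raise length. The operator $h_0\kappa-\pi H$ vanishes on $F^{2L}$, so only finitely many of its matrix entries fail to raise length. Let $h$ be the sum of all these terms and entries. It is a Toeplitz operator, and $\tilde h-h$ raises length. Take for $\pi_0$ the length preserving part of $\pi$. It is a projector with the same trace as $\pi$ on $C/F^L$, so it has the same rank.
\end{proof}

\subsection{Homotopy for a deformed differential}
Fix $\ell\ge1$ such that, for both complexes, $h$ lowers length by at most $\ell$ and $\pi_0$ kills $F^{\ell+1}$. Put
\[
p:=\ell+2.
\]
Extend all operators $R$--linearly to $C[[t]]$. Give each letter weight $1$ and each $t_a$ weight $p$. For an element, $\ord$ denotes the least weight that occurs in it. For an operator, it denotes the least change of weight.

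Let $\varphi=\sum_j\varphi_j$ be the decomposition of an element by weight. For $0<r\le1$ put
\[
\|\varphi\|_r:=\sum_j\|\varphi_j\|_1\,r^j,\qquad \|\varphi\|'_r:=\sum_j(1+j)\|\varphi_j\|_1\,r^j.
\]
We also write $\|\cdot\|_r$ for the operator norm, which can be computed on monomials. For both elements and operators,
\begin{equation}\label{eq: shrink}
\|\varphi\|_{qr}\le q^{\ord\varphi}\|\varphi\|_r\qquad(0<q\le1).
\end{equation}
We have $\ord d_\gamma\ge\ord\gamma-1$. Applying Lemma~\ref{lemma: commutator} and \eqref{eq: shrink} to each monomial of $\gamma\in\fg[[t]]$, we get
\begin{equation}\label{eq: basic}
\|h\|_r\le cr^{-\ell},\qquad \|[d_\gamma,h]\|_r\le cr^{-\ell-1}\|\gamma\|'_r.
\end{equation}
The bracket of monomials of lengths $k$ and $k'$ has at most $k+k'$ terms, so
\begin{equation}\label{eq: bracket}
\|[\gamma,\gamma']\|_r\le r^{-1}\|\gamma\|'_r\,\|\gamma'\|'_r.
\end{equation}

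Call $\nu$ \emph{admissible} if $\nu-m$ is an odd element of $\fg[[t]]$ of order at least $p$. We do not assume that $[\nu,\nu]=0$. Every deformation of $A$ over $R$ is admissible. For an admissible $\nu$ write
\[
\Delta_\nu:=[d_\nu,h]=1-\pi_0+S_\nu.
\]
By Proposition~\ref{prop: homotopy} and the choice of $p$ we have $\ord S_\nu\ge1$. So for $|z|=1/2$ the series
\begin{equation}\label{eq: Neumann}
(z-\Delta_\nu)^{-1}=\sum_{k\ge0}\varrho(z)\big(S_\nu\varrho(z)\big)^k,\qquad \varrho(z):=\frac{1-\pi_0}{z-1}+\frac{\pi_0}{z},
\end{equation}
converges formally. Define $R$--linear operators
\[
\pi_\nu:=\oint_{|z|=1/2}(z-\Delta_\nu)^{-1}\frac{dz}{2\pi i},\qquad
h_\nu:=-h\oint_{|z|=1/2}(z-\Delta_\nu)^{-1}\frac{dz}{2\pi i\,z}.
\]
On each quotient of $C[[t]]$ by the elements of high weight, $\pi_\nu$ is the projector onto the generalized kernel of $\Delta_\nu$. The operator
\[
U_\nu:=\pi_\nu\pi_0+(1-\pi_\nu)(1-\pi_0)=1+(\pi_\nu-\pi_0)(2\pi_0-1)
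\]
satisfies $\ord(U_\nu-1)\ge1$. So it is invertible, and $\pi_\nu=U_\nu\pi_0U_\nu^{-1}$.

\begin{lemma}\label{lemma: deformed homotopy}
Let $\nu$ and $\nu'$ be admissible.
\begin{enumerate}
\item[(a)] $\ord h_\nu\ge-\ell$ and $\ord(h_\nu-h_{\nu'})\ge\ord(\nu-\nu')-2\ell-1$.
\item[(b)] There are constants $c_*,c>0$, independent of $\nu$ and $r$, such that $\|S_\nu\|_r\le c_*$ implies $\|\pi_\nu\|_r\le c$ and $\|h_\nu\|_r\le cr^{-\ell}$.
\item[(c)] If $\nu$ is a versal family, then $[d_\nu,h_\nu]=1-\pi_\nu$ and $d_\nu\pi_\nu=\pi_\nu d_\nu=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from \eqref{eq: Neumann}. Indeed, $\varrho(z)$ preserves weight, its norm does not depend on $r$, and $S_\nu-S_{\nu'}=[d_{\nu-\nu'},h]$.

In (c) we have $d_\nu^2=0$, so $d_\nu$ commutes with $\Delta_\nu$ and with its resolvent. Therefore
\[
[d_\nu,h_\nu]=-\oint\Delta_\nu(z-\Delta_\nu)^{-1}\frac{dz}{2\pi i\,z}=1-\pi_\nu.
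\]
So the image of $\pi_\nu$ is a subcomplex with the same cohomology as $C[[t]]$. It is a free $R$--module of rank $\dim H(C,d_m)$. By Theorem~\ref{theorem: formal family}(i) its cohomology has the same rank. Hence its differential vanishes over the fraction field of $R$, and so it is zero.
\end{proof}

\subsection{A convergent versal family}

\begin{proposition}\label{prop: convergent family}
There is an admissible versal family $\nu$ with $\|\nu-m^e\|_r<\infty$ for some $r>0$.
\end{proposition}

In this subsection $C=\fg$. For an admissible $\phi$ define the Newton step
\[
\phi^+:=\phi-\tfrac12h_\phi[\phi,\phi].
\]
We first show that it improves an approximation to a versal family.

\begin{lemma}\label{lemma: Newton}
Let $\nu$ be an admissible versal family, and let $\phi$ be admissible with $\ord(\nu-\phi)\ge n\ge6p$. Then $\ord(\phi^+-\phi)\ge n-\ell$. Moreover, there is an operator $X=[\xi,-]-\sum_av_a\p_a$, with $\xi\in\fg[[t]]$ even and $v_a\in R$, such that
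\[
\ord X\ge n-2p,\qquad \ord(e^X\nu-\phi^+)\ge2n-3p.
\]
\end{lemma}
\begin{proof}
Put $\varepsilon:=\nu-\phi$. From $[\nu,\nu]=0$ we get
\begin{equation}\label{eq: error}
[\phi,\phi]=[\varepsilon,\varepsilon]-2d_\nu\varepsilon.
\end{equation}
This has order at least $n$, which gives the first claim.

By Theorem~\ref{theorem: formal family}(ii), the elements $\pi_\nu(\p_a\nu)$ form an $R$--basis of the odd part of the image of $\pi_\nu$. Write $\pi_\nu\varepsilon=\sum_av_a\pi_\nu(\p_a\nu)$. A second basis is obtained by applying $U_\nu$ to a homogeneous basis of the odd part of $\pi_0\fg$, whose elements have length at most $\ell$. Since $U_\nu^{-1}\pi_\nu\varepsilon$ has order at least $n$, the coefficients of $\pi_\nu\varepsilon$ in the second basis have order at least $n-\ell$. The $v_a$ are $R$--linear combinations of them, so $\ord v_a\ge n-\ell$.

The element $\varepsilon':=\varepsilon-\sum_av_a\p_a\nu$ satisfies $\pi_\nu\varepsilon'=0$ and $d_\nu\varepsilon'=d_\nu\varepsilon$. Put $\xi:=h_\nu\varepsilon'$. Then $\ord\xi\ge n-2\ell$, which gives the bound on $\ord X$. By Lemma~\ref{lemma: deformed homotopy}(c) we have $\varepsilon'=d_\nu\xi+h_\nu d_\nu\varepsilon$. Therefore
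\[
X\nu=-d_\nu\xi-\sum_av_a\p_a\nu=h_\nu d_\nu\varepsilon-\varepsilon.
\]
This has order at least $n-\ell$. So $X^j\nu$ has order at least $2n-3p$ for $j\ge2$. Modulo terms of order at least $2n-3p$ we obtain
\[
e^X\nu\equiv\phi+h_\nu d_\nu\varepsilon\equiv\phi-\tfrac12h_\nu[\phi,\phi]\equiv\phi^+.
\]
The second congruence uses \eqref{eq: error}, and the third uses Lemma~\ref{lemma: deformed homotopy}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: convergent family}]
Let $\nu_0$ be the family of Theorem~\ref{theorem: formal family}. Let $\phi_0$ be obtained from it by dropping all terms of weight at least $6p$. Put $\phi_{k+1}:=\phi_k^+$ and $n_k:=3p(2^k+1)$, so that $n_{k+1}=2n_k-3p$.

The operator $e^X$ of Lemma~\ref{lemma: Newton} is the composite of a change of coordinates and a gauge transformation. So the lemma gives admissible versal families $\nu_{k+1}=e^{X_k}\nu_k$ with $\ord(\nu_k-\phi_k)\ge n_k$. Since $\ord X_k\to\infty$, the products $e^{X_k}\cdots e^{X_0}$ converge formally. The common formal limit $\nu$ of $\nu_k$ and $\phi_k$ is therefore an admissible versal family.

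It remains to estimate $\nu$. We construct a decreasing sequence of radii $r_k$, bounded away from zero, such that
\begin{equation}\label{eq: induction}
\|\phi_k-\phi_0\|'_{r_k}\le(1-2^{-k})\,r_k^p.
\end{equation}
For $k=0$ this holds with any $r_0$. As $\phi_0$ is a finite sum and $\ord S_{\phi_0}\ge1$, we have $\|S_{\phi_0}\|_r\le cr$. So \eqref{eq: induction} and \eqref{eq: basic} imply $\|S_{\phi_k}\|_{r_k}\le cr_k$, with $c$ independent of $k$ and of the radii. Choose $r_0<1$ with $cr_0\le c_*$.

Assume \eqref{eq: induction} for some $k$. By Lemma~\ref{lemma: deformed homotopy}(b) and \eqref{eq: bracket}, the increment $\delta_k:=\phi_{k+1}-\phi_k$ satisfies
\[
\|\delta_k\|_{r_k}\le c_0r_k^{-p},\qquad \ord\delta_k\ge n_k':=n_k-\ell\ge4p,
\]
where $c_0\ge1$ does not depend on $k$. Define $q_k\in(0,1)$ and $r_{k+1}$ by
\begin{equation}\label{eq: radii}
q_k^{\,n_k'/4}=\frac{r_k^{2p}}{2^{k+1}c_0(1+n_k')},\qquad r_{k+1}:=q_kr_k.
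\end{equation}
The sequence $(1+j)^{1/j}$ decreases, so $(1+j)q_k^{j/2}\le1$ for all $j\ge n_k'$. Therefore
\[
\|\delta_k\|'_{r_{k+1}}\le q_k^{\,n_k'/2}c_0r_k^{-p}\le q_k^{\,p}\,q_k^{\,n_k'/4}c_0r_k^{-p}\le2^{-k-1}r_{k+1}^p.
\]
Since $\ord(\phi_k-\phi_0)\ge p$, the bound \eqref{eq: induction} stays true when $r_k$ is replaced by $r_{k+1}$. Adding the two bounds gives \eqref{eq: induction} for $k+1$.

By \eqref{eq: radii},
\[
\log\frac1{r_{k+1}}=\Big(1+\frac{8p}{n_k'}\Big)\log\frac1{r_k}+\frac{4}{n_k'}\log\big(2^{k+1}c_0(1+n_k')\big).
\]
The numbers $n_k'$ grow geometrically, so this sequence is bounded. Hence $r:=\lim r_k$ is positive, and \eqref{eq: induction} gives $\|\nu-\phi_0\|_r\le1$.
\end{proof}

\subsection{Gevrey estimates for the connection}
Fix a submultiplicative matrix norm with $\|1\|=1$. For a matrix $a=\sum a_{I,k}t^Iu^k$ over $R[[u]]$ define its \emph{majorant}
\[
\widehat a(z,x):=\sum_{I,k}\|a_{I,k}\|\,z^{|I|}\,\frac{x^k}{k!}.
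\]
We say that $a$ is \emph{Gevrey} if $\widehat a$ converges near the origin. Write $\ll$ for coefficientwise inequality. Directly from the definition,
\begin{equation}\label{eq: majorants}
\widehat{ab}\ll\widehat a\,\widehat b,\qquad
\sum_i\widehat{\p_ia}=\p_z\widehat a,\qquad
\widehat{a}=\p_x\widehat{ua}.
\end{equation}
If $a$ has no constant term, the majorant of $(1+a)^{-1}$ is $\ll(1-\widehat a\,)^{-1}$. So the class of Gevrey matrices is closed under products and inverses. It is also closed under $u\p_u$, and under division by $u$ when that is possible.

\begin{proposition}\label{prop: Gevrey}
For the family $\nu$ of Proposition~\ref{prop: convergent family}, the module $\cH_R$ has a basis in which the matrices of $u\nabla_1,\dots,u\nabla_\mu$ and $u^2\nabla_u$ are Gevrey.
\end{proposition}
\begin{proof}
Now take $C=D$, and let $B^*$ be the transpose of the Connes operator. The complex $(D[[t,u]],d_\nu+uB^*)$ is the $R[[u]]$--linear dual of the negative cyclic complex. The latter is homotopy equivalent to its homology, which is free. So the cohomology of the dual complex is the dual module, and the transposes of \eqref{eq: Getzler} induce the dual connection. It is enough to find a basis of this cohomology, homogeneous for parity, with Gevrey matrices.

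Put $V:=(\pi_0D)\otimes R$. Define $i:=U_\nu|_V:V\to D[[t]]$ and $\pr:=\pi_0U_\nu^{-1}:D[[t]]\to V$. By Lemma~\ref{lemma: deformed homotopy}(c),
\[
d_\nu\, i=0,\qquad \pr d_\nu=0,\qquad \pr i=1,\qquad [d_\nu,h_\nu]=1-i\pr.
\]
Apply the perturbation lemma, in the form that needs no side conditions \cite{Cr}, to the perturbation $uB^*$. It gives a differential on $V[[u]]$ and quasi-isomorphisms
\[
i_u=\sum_{k\ge0}(-u)^k(h_\nu B^*)^k\,i,\qquad \pr_u=\sum_{k\ge0}(-u)^k\pr\,(B^*h_\nu)^k
\]
that are inverse to each other on cohomology. The differential on $V[[u]]$ is zero, by Theorem~\ref{theorem: formal family}(i) and the rank count used above. So a basis of $\pi_0D$ gives a basis of the cohomology. The required matrices are those of $\pr_u\circ\, u\nabla_a\circ i_u$ and $\pr_u\circ\, u^2\nabla_u\circ i_u$.

Choose $r_0\le1/2$ with $\|\nu-m^e\|_{2r_0}<\infty$. By \eqref{eq: basic} the norm $\|S_\nu\|_{r_0}$ is finite. Both $S_\nu$ and $U_\nu-1$ have positive order. So, by \eqref{eq: shrink} and Lemma~\ref{lemma: deformed homotopy}(b), we can decrease $r_0$ so that $h_\nu$, $U_\nu$ and $U_\nu^{-1}$ are bounded for $\|\cdot\|_r$, uniformly in $r\in[r_0/4,r_0]$.

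The operator $B^*$ sends a monomial of length $j$ to a signed sum of at most $j$ monomials of length $j-1$. Hence
\[
\|B^*\psi\|_{r'}\le\frac{\|\psi\|_r}{r-r'}\qquad(r'<r).
\]
Cut $[3r_0/4,r_0]$ into $k$ equal parts and use one part for each factor $B^*$. This bounds the norm of $(h_\nu B^*)^k$, from radius $r_0$ to radius $3r_0/4$, by $(ck)^k\le(ce)^kk!$. The same bound holds for $(B^*h_\nu)^k$ from radius $r_0/2$ to radius $r_0/4$.

Apart from $u^2\p_u$, the operators $u\nabla_a$ and $u^2\nabla_u$ have degree at most one in $u$. Their coefficients are made of $\p_a$, $\Gamma$ and the transposes of $b\{\varphi\}$ and $B\{\varphi\}$, where $\varphi$ is $\p_a\nu$ or $\sum(2-k)\nu^{(k)}$. Expand $\nu$, $\varphi$ and the argument into monomials. Each of these operators then produces a signed sum of monomials. Their number is bounded by a fixed polynomial in the weights of the inputs, and their weight is at least the total weight of the inputs minus $p$. Since $\nu$ converges at radius $2r_0$, these operators are bounded from radius $3r_0/4$ to radius $r_0/2$.

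Compose the three estimates and use $j!\,(k-j)!\le k!$. The coefficient of $u^k$ in any matrix entry has $\|\cdot\|_{r_0/4}$--norm at most $c^{k+1}k!$. So the matrices are Gevrey.
\end{proof}

\subsection{Passage to flat coordinates}\label{section: flat coordinates}
We need two lemmas. The first is a standard fact on regular singularities.

\begin{lemma}\label{lemma: regular}
Let $y\in\CC[[u]]^n$ solve $u^2\p_uy=\Omega(u)y$, where $\Omega$ is Gevrey and the system is formally regular singular. Then $y$ is Gevrey.
\end{lemma}
\begin{proof}
There is a $\CC[[u]]$--lattice in $\CC((u))^n$ on which the system has a simple pole. After scaling by a power of $u$, it contains $y$. Truncating a basis, we get a basis of this lattice made of Laurent polynomials. The change to this basis and its inverse are rational in $u$. So we may assume that $u\p_uy=\Omega'y$ with $\Omega'$ Gevrey.

The coefficients satisfy $(k-\Omega'_0)y_k=\sum_{j\ge1}\Omega'_jy_{k-j}$, and $\|(k-\Omega_0')^{-1}\|\le1$ for large $k$. Let $\omega$ be the majorant of $\Omega'-\Omega_0'$. Then $\widehat y\ll P+\omega\,\widehat y$ for some polynomial $P$ with non-negative coefficients. Hence $\widehat y\ll P/(1-\omega)$.
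\end{proof}

\begin{lemma}\label{lemma: Birkhoff}
Let $\Omega_1,\dots,\Omega_\mu$ be Gevrey square matrices. Let $Q$ be a matrix over $R[[u]]$ and let $\Phi_1,\dots,\Phi_\mu$ be matrices over $R$ such that
\[
u\,\p_aQ=Q\Phi_a-\Omega_aQ,\qquad Q|_{t=0}=1.
\]
Then $Q$ is Gevrey and the series $\Phi_a$ converge.
\end{lemma}
\begin{proof}
Let $q$ be the majorant of $Q-1$ and put $\omega:=\sum_a\widehat\Omega_a$. Setting $u=0$ gives $\Phi_a=(Q^{-1}\Omega_aQ)|_{u=0}$. So
\begin{equation}\label{eq: Phi}
\sum_a\widehat\Phi_a\ll\omega\,\frac{1+q}{1-q}.
\end{equation}
By \eqref{eq: majorants},
\[
\p_zq=\p_x\sum_a\widehat{u\,\p_aQ}\ \ll\ \p_x\Big(\omega\,\frac{(1+q)^2}{1-q}+\omega\,(1+q)\Big)=\p_x\Big(2\omega\,\frac{1+q}{1-q}\Big).
\]
Also $q(0,x)=0$. The series $\omega$ converges. So by the Cauchy--Kovalevskaya theorem the problem
\[
\p_zY=\p_x\Big(2\omega\,\frac{1+Y}{1-Y}\Big),\qquad Y(0,x)=0,
\]
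has a solution holomorphic near the origin.

The coefficient of $z^jx^k$ on the right hand side is a polynomial, with non-negative coefficients, in the coefficients of $Y$ of degree at most $j$ in $z$. Induction on $j$ gives $q\ll Y$. So $q$ converges, and \eqref{eq: Phi} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: convergence}]
The Frobenius structure does not depend on the choice of a versal family. We use the one of Proposition~\ref{prop: convergent family}. Let $\mathbf e$ be the basis of Proposition~\ref{prop: Gevrey}, and let $\mathbf s=(s_1,\dots,s_\mu)$ be the basis of Theorem~\ref{theorem: formal Frobenius}. Write $\mathbf s=\mathbf e\,Q$.

At $t=0$ the elements $s_a$ form a basis of $\cB$, and $u^2\nabla_u\cB\subset\cH\cap u^2\cL=\cB\oplus u\cB$. So the matrix $\Xi$ of $u^2\nabla_u$ in this basis is a polynomial in $u$. Let $\Omega_u$ be its Gevrey matrix in the basis $\mathbf e|_{t=0}$. Then $Q_0:=Q|_{t=0}$ satisfies
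\[
u^2\p_uQ_0=Q_0\,\Xi-\Omega_uQ_0.
\]
This is the equation for horizontal sections of $\End(\cK)$, so it is regular singular. By Lemma~\ref{lemma: regular} the matrix $Q_0$ is Gevrey. Replacing $\mathbf e$ by $\mathbf e\,Q_0$, we may assume that $Q|_{t=0}=1$.

Write $u\nabla_a\mathbf e=\mathbf e\,\Omega_a$ and $u\nabla_a\mathbf s=\mathbf s\,\Phi_a$. By \eqref{eq: Frobenius}, $\Phi_a$ is the matrix of multiplication by $\p/\p t_a$ in the frame $\p/\p\tau_b$. In particular it does not depend on $u$. We have $u\,\p_aQ=Q\Phi_a-\Omega_aQ$, so the $\Phi_a(t)$ converge by Lemma~\ref{lemma: Birkhoff}.

Applied to the constant vector that represents the unit, $\Phi_a$ gives the column $(\p\tau_b/\p t_a)_b$. So the change of coordinates $t\mapsto\tau$ converges, and so does its inverse. The structure constants in flat coordinates are the entries of the matrices $\sum_a(\p t_a/\p\tau_b)\,\Phi_a$. They are convergent series in $\tau$.
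\end{proof}

\subsection{Proof of Theorem~\ref{theorem: main}}\label{section: end}
Part (a) follows from Theorem~\ref{theorem: convergence} and Proposition~\ref{prop: sectors}.

{\bf The primitive form.}
A $G$--invariant primitive form of $f$ exists by Corollary~\ref{corollary: invariant form}. Let $\zeta_f$ be any such form, with primitive datum $(\cL_f,\zeta_{f,0})$.

The group $\widehat G:=\Hom(G,\CC^*)$ acts on $\MF_G(f)$ by tensor product. Equivalently, it acts on $A_f\rtimes G$ by automorphisms that fix $A_f$ and rescale the group elements. By the definition of $\rho_g$, a character $\chi$ acts on the sector of $g$ by $\chi(g)$. It preserves $\nabla_u$ and $K$.

By Proposition~\ref{prop: induction}(a), $K$ restricts to a pairing on $\cH_\tw$. So Proposition~\ref{prop: sectors} and Lemma~\ref{lemma: opposite} give a $\widehat G$--stable opposite subspace $\cL_\tw$ for $\cH_\tw$. Put
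\[
\cL:=\ind(\cL_f)\oplus\cL_\tw,\qquad \zeta_0:=\ind(\zeta_{f,0}).
\]
By Proposition~\ref{prop: induction}(a), the space $\ind(\cL_f)=\ind(\cL_f^G)$ is opposite for $\cH_\id$, and $\cL$ is opposite for $\cH_{f,G}$. The element $\zeta_0$ is homogeneous of the same weight as $\zeta_{f,0}$. Its class is a generator by Proposition~\ref{prop: induction}(b). So $(\cL,\zeta_0)$ is a primitive datum. Let $\zeta$ be its primitive form.

{\bf $G$--grading.}
The datum is invariant under $\widehat G$. By naturality, $\widehat G$ acts by automorphisms on $M^\zeta_{(f,G)}$. By \eqref{eq: zeta}, this action is the linear action on $u\cL/\cL\cong\cH_{f,G}/u\cH_{f,G}$ in flat coordinates.

{\bf Invariant sector.}
Take a $G$--equivariant universal unfolding of $f$. Let $F$ be its restriction to the fixed locus $(M_f^{\zeta_f})^G$, with coordinates $t'$. Then $F$ is $G$--invariant, and $A_F\rtimes G$ is a deformation of $A_{f,G}$. It is the pull-back of the versal family along a formal map
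\[
\Psi:(M_f^{\zeta_f})^G\to M^\zeta_{(f,G)}.
\]
The inclusion $A_F\subset A_F\rtimes G$ is a strict morphism, so it commutes with the operators \eqref{eq: Getzler}. After parallel transport, the induced map on negative cyclic homology is therefore the constant map $\ind$. It sends the restriction of $\zeta_f$ to an element of $\Psi^*\cH_R\cap(\zeta_0+\cL[[t']])$. This intersection has a single element, so on the fixed locus
\begin{equation}\label{eq: restriction}
\Psi^*\zeta=\ind(\zeta_f),\qquad \Psi^*\tau=\ind(\tau_f),
\end{equation}
where $\tau_f$ denotes the flat coordinates of $M_f^{\zeta_f}$.

The map $\tau_f$ is $G$--equivariant, so it identifies the fixed locus with $(u\cL_f/\cL_f)^G$. By \eqref{eq: restriction}, $\Psi$ is linear in flat coordinates and is an isomorphism onto the subspace where the twisted coordinates vanish. The unit, the Euler field, and the product of two vector fields tangent to the fixed locus are all tangent to it. Apply $\ind$ to the formulae \eqref{eq: Frobenius} for $\zeta_f$ and use \eqref{eq: restriction}. We find that $\Psi$ preserves $\circ$, $e$ and $E$. By Proposition~\ref{prop: induction}(a), it multiplies the categorical metric by $|G|$. This proves (b).

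{\bf Degrees.}
Take the datum of Corollary~\ref{corollary: invariant form}, so that $\beta_0=\alpha_f-N/2$. By Lemma~\ref{lemma: opposite} and Proposition~\ref{prop: sectors}, $\cB$ has a homogeneous basis. Its weights are the numbers $\alpha-N_g/2$ attached to the invariant classes of the sectors. Part (c) now follows from Theorem~\ref{theorem: formal Frobenius}. \qed

\section{Examples}\label{section: examples}

\subsection{Cusp polynomial with a diagonal group}
Let
\[
f=x_1^{a_1'}+x_2^{a_2'}+x_3^{a_3'}-c^{-1}x_1x_2x_3,\qquad \sum_i\frac1{a_i'}<1,
\]
and let $G\subset\SL_3(\CC)$ be a diagonal symmetry group. As in \cite{BT}, let $K_i\subset G$ be the subgroup fixing $x_i$, and put $a_i:=a_i'/|G/K_i|$.

The exponents of $f$ are $1$, $2$ and $1+k/a_i'$ with $1\le k<a_i'$. They belong to the forms $d^3x$, $x_1x_2x_3\,d^3x$ and $x_i^k\,d^3x$. The even twisted sectors are those of the elements $g\in K_i\setminus\{\id\}$. There $f^g=x_i^{a_i'}$, and the form $x_i^{k-1}dx_i$ has exponent $k/a_i'$. In both cases the form indexed by $k$ is invariant exactly when $|G/K_i|$ divides $k$.

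Theorem~\ref{theorem: main} gives a holomorphic Frobenius manifold of conformal dimension $1$ and rank
\[
2+\sum_{i=1}^3|K_i|\,(a_i-1).
\]
Its flat coordinates have degrees $1$, $0$ and $(a_i-j)/a_i$ with $1\le j<a_i$, the last ones repeated $|K_i|$ times. These are the rank and the degrees prescribed in \cite{BT}. Our germ is centred at a fixed $c\ne0$, and we do not address the axioms of \cite{BT} that concern the limit $c\to0$.

\subsection{An orbifold with no crepant resolution}
Let $f=x_1^9+\dots+x_6^9+x_1x_2\cdots x_6$, and let $G=\ZZ/3$ act by scalars. The non-trivial elements have ages $2$ and $4$. So $\CC^6/G$ is terminal and has no crepant resolution.

The polynomial $f$ is non-degenerate for its Newton polyhedron, and $(1,\dots,1)$ is a vertex of that polyhedron. Hence $\alpha_f=1$ by \cite{SaM3}. The two twisted sectors have $N_g=0$. Theorem~\ref{theorem: main}(c) gives conformal dimension $4$ and two twisted coordinates of degree $-1$. Other coordinates have positive degree, so homogeneity does not force the potential to be polynomial in the twisted ones. By Theorem~\ref{theorem: main}(a) it is holomorphic in all coordinates near the origin.

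\begin{thebibliography}{SaM3}
\small
\bibitem[AT]{AT} L.~Amorim, J.~Tu, \emph{Categorical primitive forms of Calabi--Yau $A_\infty$--categories with semi-simple cohomology}, arXiv:1909.05319.
\bibitem[Bar]{Bar} S.~Barannikov, \emph{Quantum periods, I. Semi-infinite variations of Hodge structures}, Int. Math. Res. Not., no.~23, 1243--1264, (2001).
\bibitem[BR]{BR} A.~Basalaev, A.~Rarovskii, \emph{Orbifold Saito theory of A and D type singularities}, arXiv:2507.07609.
\bibitem[BT]{BT} A.~Basalaev, A.~Takahashi, \emph{Mirror symmetry for a cusp polynomial Landau--Ginzburg orbifold}, Int. Math. Res. Not., (2022).
\bibitem[CLT]{CLT} A.~C\u ald\u araru, S.~Li, J.~Tu, \emph{Categorical primitive forms and Gromov--Witten invariants of $A_n$ singularities}, arXiv:1810.05179.
\bibitem[Ch]{Ch} Z.~Chen, \emph{$p$--curvature in non-commutative Hodge theory and the Kontsevich--Soibelman operad}, arXiv:2609.26765.
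\bibitem[CKS]{CKS} D.~Choa, B.~Kim, B.~Sreedhar, \emph{Riemann--Roch for stacky matrix factorizations}, arXiv:2202.04418.
\bibitem[CCIT]{CCIT} T.~Coates, A.~Corti, H.~Iritani, H.-H.~Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom., 114, 41--115, (2020).
\bibitem[Co]{Co} G.~Cotti, \emph{Degenerate Riemann--Hilbert--Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, arXiv:2011.04498.
\bibitem[Cr]{Cr} M.~Crainic, \emph{On the perturbation lemma, and deformations}, arXiv:math/0403266.
\bibitem[Du]{Du} B.~Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math., 1620, 120--348, Springer, (1996).
\bibitem[Dy]{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J., 159, 223--274, (2011).
\bibitem[vG]{vG} O.~van Garderen, \emph{Cyclic $A_\infty$--algebras and Calabi--Yau structures in the analytic setting}, arXiv:2306.00771.
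\bibitem[Ge]{Ge} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math. Conf. Proc., 7, 65--78, (1993).
\bibitem[HLP]{HLP} D.~Halpern-Leistner, D.~Pomerleano, \emph{Equivariant Hodge theory and noncommutative geometry}, Geom. Topol., 24, 2361--2433, (2020).
\bibitem[HLL]{HLL} W.~He, S.~Li, Y.~Li, \emph{Unfolding of orbifold LG B-models: a case study}, arXiv:1904.09426.
\bibitem[He]{He} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Tracts in Math., 151, (2002).
\bibitem[Ir]{Ir} H.~Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz}, J. Reine Angew. Math., 610, 29--69, (2007).
\bibitem[KS]{KS} M.~Kontsevich, Y.~Soibelman, \emph{Notes on $A_\infty$--algebras, $A_\infty$--categories and non-commutative geometry}, Lecture Notes in Phys., 757, 153--219, Springer, (2009).
\bibitem[LH]{LH} K.~Lef\`evre-Hasegawa, \emph{Sur les $A_\infty$--cat\'egories}, arXiv:math/0310337.
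\bibitem[LLS]{LLS} C.~Li, S.~Li, K.~Saito, \emph{Primitive forms via polyvector fields}, arXiv:1311.1659.
\bibitem[OS]{OS} H.~Ohta, F.~Sanda, \emph{Meromorphic connections in filtered $A_\infty$ categories}, arXiv:1904.02609.
\bibitem[PV]{PV} A.~Polishchuk, A.~Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J., 161, 1863--1926, (2012).
\bibitem[Po]{Po} L.~Positselski, \emph{Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence}, Mem. Amer. Math. Soc., 212, (2011).
\bibitem[Ro]{Ro} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory, 1, 193--256, (2008).
\bibitem[SaK]{SaK} K.~Saito, \emph{Period mapping associated to a primitive form}, Publ. RIMS, 19, 1231--1264, (1983).
\bibitem[SaM1]{SaM1} M.~Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst. Fourier, 39, 27--72, (1989).
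\bibitem[SaM2]{SaM2} M.~Saito, \emph{Period mapping via Brieskorn modules}, Bull. Soc. Math. France, 119, 141--171, (1991).
\bibitem[SaM3]{SaM3} M.~Saito, \emph{Exponents and Newton polyhedra of isolated hypersurface singularities}, Math. Ann., 281, 411--417, (1988).
\bibitem[SS]{SS} J.~Scherk, J.~Steenbrink, \emph{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann., 271, 641--665, (1985).
\bibitem[She]{She} N.~Sheridan, \emph{Formulae in noncommutative Hodge theory}, arXiv:1510.03795.
\bibitem[Shk]{Shk} D.~Shklyarov, \emph{Matrix factorizations and higher residue pairings}, Adv. Math., 292, 181--209, (2016).
\bibitem[Ta]{Ta} A.~Takahashi, \emph{From Calabi--Yau dg categories to Frobenius manifolds via primitive forms}, arXiv:1503.09099.
\bibitem[Tu1]{Tu1} J.~Tu, \emph{Categorical Saito theory, I: A comparison result}, arXiv:1902.04596.
\bibitem[Tu2]{Tu2} J.~Tu, \emph{Categorical Saito theory, II: Landau--Ginzburg orbifolds}, Adv. Math., 384, 107744, (2021); arXiv:1910.00037.
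\bibitem[Tu3]{Tu3} J.~Tu, \emph{The Bogomolov--Tian--Todorov theorem of cyclic $A_\infty$--algebras}, arXiv:1903.02107.
\bibitem[Va]{Va} A.~Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR Izv., 18, 469--512, (1982).
\end{thebibliography}
\end{document}
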